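\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,combelow,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\sls}{\mathfrak{sl}_2^*(\mathbb{R})}
\newcommand{\spc}{\mathrm{spin}^c}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Push}{\mathrm{Push}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}[section]

\title{Generic Poisson structures on $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that every closed oriented $5$-manifold carries a generic Poisson structure whose singular leaves are all transversely isomorphic to $\sls$. This includes the manifolds which are not $\spc$, where singular leaves cannot be avoided.
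\end{abstract}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth manifold of odd dimension. The bundle $\wedge^2TM$ is stratified by corank, and the strata of corank $1,3,5,\ldots$ have codimension $0,3,10,\ldots$. A bivector field
\[\pi\in\Gamma(\wedge^2TM)\]
is called \emph{generic} if it is transverse to all strata. Such fields are dense, so every manifold has one. The existence problem changes completely if we also impose the Poisson equation
\[[\pi,\pi]=0,\]
which is overdetermined in dimension greater than three.

Suppose that $\pi$ is generic and Poisson, and that $\dim M=5$. By Weinstein's splitting theorem \cite{Wein}, transversality at a point of corank $3$ means that the $3$-dimensional isotropy Lie algebra is perfect, hence isomorphic to $\mathfrak{so}_3(\R)$ or $\mathfrak{sl}_2(\R)$. So $\pi$ is a foliation by symplectic $4$-manifolds, with singularities along a closed symplectic surface. The transverse structure is linearizable in the first case \cite{Conn}. M\u{a}rcu\cb{t} and Zeiser computed the Poisson cohomology of the second model, and they name the study of generic Poisson structures in odd dimension as the origin of that work \cite{MZ}. Here we address the basic global question about this class: which closed manifolds carry such a structure?

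The constructions in the literature which are closest to this question fall into the following groups.
\begin{itemize}
\item \underline{Dimension three}. On an oriented $3$-manifold, a Poisson structure is the same as an integrable $1$-form. The differential of a Morse function gives a generic one. See \cite{ESTV} for Morse--Bott foliations, and for obstructions that appear in dimension five.
\item \underline{Regular structures}. These are the generic structures without singular leaves. Mitsumatsu found one on $S^5$ \cite{Mit}, and Mori on $S^4\times S^1$ \cite{Mori}. The former is the pullback of the Reeb foliation by a Lefschetz fibration \cite{KKMM}. There are general existence results on open manifolds \cite{FF}, and for leafwise conformal symplectic structures \cite{GT}. All of this requires an almost contact structure.
\item \underline{Even dimensions}. Generic Poisson structures on $4$-manifolds are the log-symplectic ones. They can be built from achiral Lefschetz fibrations \cite{CK}, which exist after a surgery \cite{EF}. Similarly, fibrations with folds give near-symplectic forms \cite{ADK}.
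\end{itemize}

In this paper we show that on closed oriented $5$-manifolds there is no obstruction at all (Theorem \ref{main}), and that the model $\sls$ alone suffices.

The main case is that of a manifold which is not almost contact. Then the singular leaves are forced to represent a non-zero homology class, the dual of $W_3(M)$. For certain hyperbolic manifolds, one of them must have genus at least two. Most of the work goes into building a piece of $M$ which contains this class and which can be joined to the rest of the manifold.

The paper is organized as follows. Section \ref{sec:main} contains the statements. In Section \ref{sec:geom} we relate singular leaves to $W_3$ and to symplectic sums, and we list some questions. In Section \ref{sec:fib} we put Poisson structures on fibrations over $3$-manifolds. In Section \ref{sec:red} we reduce the main theorem to a topological statement, which is proven in Section \ref{sec:top}.

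The proof has three steps:
\begin{itemize}
\item[1.] Enclose the obstruction $W_3(M)$ in a block which fibers over the $3$-ball, with one fold.
\item[2.] Extend the fibration using contact topology on the complement of the block. Here we rely on the theorems of Borman--Eliashberg--Murphy \cite{BEM} and Honda--Huang \cite{HH}.
\item[3.] Close up the fibers by doubling them, and pull back a singular foliation from the base.
\end{itemize}

\section{The main result}\label{sec:main}

As in \cite{MZ}, we identify $\sls$ with $\R^3$, so that the linear Poisson structure and its basic Casimir function are
\[\pi_0=x\,\partial_y\wedge\partial_z+y\,\partial_z\wedge\partial_x-z\,\partial_x\wedge\partial_y,\qquad f=x^2+y^2-z^2.\]
A non-zero constant multiple of $\pi_0$ is linearly isomorphic to $\pi_0$. A $2$-dimensional leaf of a Poisson $5$-manifold will be called an \emph{$\mathfrak{sl}_2$-leaf} if its transverse Poisson structure is isomorphic to the germ of $\pi_0$ at $0$.

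\begin{theorem}\label{main}
Every closed oriented $5$-manifold admits a smooth Poisson structure which has rank four outside of finitely many closed $\mathfrak{sl}_2$-leaves. In particular, it admits a generic Poisson structure.
\end{theorem}

Let $W_3(M)\in H^3(M;\Z)$ be the integral Stiefel--Whitney class. It satisfies $2W_3(M)=0$, and it vanishes precisely when $M$ is $\spc$. In Subsection \ref{sub:W3} we prove:

\begin{proposition}\label{W3}
For a generic Poisson structure on a closed oriented $5$-manifold $M$, the singular leaves, suitably oriented, represent the Poincar\'e dual of $W_3(M)$.
\end{proposition}

So for $W_3(M)\neq0$, for example on $SU(3)/SO(3)$, the word ``generic'' in the theorem cannot be replaced by ``regular''. There are also closed oriented hyperbolic $5$-manifolds with $W_3\neq 0$ \cite{Chen}. Spheres and tori in a closed hyperbolic manifold are null-homologous, and we obtain:

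\begin{corollary}
There are closed $5$-manifolds which admit generic Poisson structures, but on which every such structure has a singular leaf of genus at least two.
\end{corollary}

\section{Geometric interpretation}\label{sec:geom}

\subsection{Singular leaves as obstructions}\label{sub:W3}

Let $S$ be a closed oriented surface in $M$, with components $S_i$, and let $\s$ be a $\spc$ structure on $M\setminus S$. The class $c_1(\s)$ takes an even value $2k_i$ on the $2$-sphere linking $S_i$. The integers $k_i$ are the obstruction to extending $\s$ over $S$, and so
\begin{equation}\label{eq:W3}
W_3(M)=\mathrm{PD}\Big(\sum_i k_i[S_i]\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{W3}]
Off the singular set, the tangent bundle of the leaves is symplectic and defines a $\spc$ structure. On a small $3$-ball transverse to a singular leaf, this bundle is the sum of a trivial bundle and the kernel of a $1$-form with one non-degenerate zero. This kernel has Euler number $\pm2$ on the linking sphere. Hence $k_i=\pm1$ in \eqref{eq:W3}.
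\end{proof}

\subsection{Folds and symplectic sums}\label{sub:fold}

Let $X_+\to Z$ be a bundle of oriented surfaces over a closed oriented surface. Suppose that it contains a subbundle $\PP\times[-1,1]$, where $\PP\to Z$ is a principal circle bundle. The fiber of $\PP$ will be called the \emph{neck}. Let $S^1$ act on $\sls$ by rotation about the $z$-axis, and for small $\epsilon>0$ put
\[\mathcal{N}:=\PP\times_{S^1}\{\,|f|\le\epsilon,\ |z|\le1\,\}.\]
Using $f$ and $z$ as coordinates near $|z|=1$, glue $\mathcal N$ to
\[\big(X_+\setminus\PP\times(-1,1)\big)\times[-\epsilon,\epsilon].\]
We call the result, with its map to $Z\times[-\epsilon,\epsilon]$, the \emph{fold} along $\PP$. It is a cobordism from $X_+$ to the bundle $X_-$ obtained by fiberwise surgery on the neck. Its \emph{singular surface} is the zero section of $\mathcal N$.

In Lemma \ref{lem:fold} this surface will be an $\mathfrak{sl}_2$-leaf. Crossing it from $X_-$ to $X_+$ amounts to a symplectic sum along two sections, in the sense of \cite{Go95}.

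\subsection{Questions}

Our construction produces non-compact leaves, and more singular leaves than Proposition \ref{W3} requires. It therefore does not answer the following questions.

\begin{question}
Which surfaces dual to $W_3(M)$ are the singular set of a generic Poisson structure?
\end{question}

\begin{question}
Does every closed oriented $5$-manifold admit a generic Poisson structure with a Morse--Bott Casimir function?
\end{question}

\section{Poisson structures on fibrations}\label{sec:fib}

\subsection{Singular foliations of the base}

Let $N$ be a compact oriented $3$-manifold. A \emph{saddle form} on $N$ is a $1$-form $\beta$ with the following properties:
\begin{itemize}
\item $\beta\wedge\dif\beta=0$;
\item near each zero, $\beta=\pm\dif f$ in suitable coordinates;
\item near $\partial N$, $\beta=\pm\dif s$, for a function $s$ defining the boundary.
\end{itemize}
Choose a volume form which is constant in the coordinates at the zeros. It turns $\beta$ into a Poisson structure $\pi_N$, which near each zero is a multiple of $\pi_0$. Let $\omega_N$ be the area form of $\pi_N$ on the $2$-dimensional leaves.

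\begin{lemma}\label{lem:base}
Let $N_0$ be a compact domain in the interior of $N$, possibly empty, and let $\eta$ be a nowhere vanishing closed $1$-form on $N_0$. Then $\eta$ extends to a saddle form on $N$. The coorientations that it induces on the components of $\partial N$ can be prescribed.
\end{lemma}

\begin{proof}
Take an outer collar $\partial N_0\times[0,3]$ with coordinate $s$, and let $\zeta$ be the pullback of $\eta|_{\partial N_0}$ to it. Extend $\eta$ over the collar as a closed form with non-degenerate zeros, equal to $\zeta+\dif s$ for $s\ge1$. There, replace it by $\chi(s)\zeta+\dif s$, where $\chi=1$ near $s=1$ and $\chi=0$ for $s\geq 2$. This form is integrable. Extend it to the rest of $N$ by the differential of a Morse function with the required behaviour at the boundary.

It remains to remove the zeros of index $0$ and $3$. Each lies in a ball bounded by a spherical leaf. A ball is a solid torus with one $2$-handle attached. So we can refill it with a Reeb component and one saddle, keeping the form near the boundary.
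\end{proof}

\subsection{Lefschetz fibrations}

By a \emph{Lefschetz fibration} $q:X\to N$ we mean a proper map from an oriented $5$-manifold, with connected $2$-dimensional fibers, whose critical points have the oriented local model
\[\mathbb{C}^2\times\R\to\mathbb{C}\times\R,\qquad (z_1,z_2,t)\mapsto(z_1z_2,t).\]
We require $q$ to embed the critical set. Its image $L$ is a $1$-manifold, oriented by $t$. Over a surface which is positively transverse to $L$ we obtain an ordinary Lefschetz fibration. If the fibers have boundary, then $q$ comes with a trivialization near it.

The next lemma is the construction of Thurston and Gompf \cite{Go05}, applied along the leaves. We allow $N$ to be a compact domain in a manifold with a saddle form $\beta$, provided that $\beta$ has no zeros on $\partial N$.

\begin{lemma}\label{lem:lef}
Let $q:X\to N$ be a Lefschetz fibration with closed fibers and non-separating vanishing cycles. Assume that $\beta$ is positive along $L$, and that $a\in H^2(X;\R)$ is positive on the fiber. Then $X$ has a Poisson structure whose leaves are the preimages of the leaves of $\pi_N$, whose leafwise form is positive on the fibers, and whose singular leaves are $\mathfrak{sl}_2$-leaves.

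Suppose that, over a neighborhood of a compact set $A$ containing no zeros of $\beta$, we are given a closed $2$-form $\Omega_0$ in the class $a$. Suppose that $\Omega_0$ is leafwise symplectic, positive on the fibers, and K\"ahler in the Lefschetz charts. Then the leafwise form can be taken equal to $\Omega_0$ over $A$.
\end{lemma}

\begin{proof}
Along the critical set, fix a complex structure $J$ on the tangent spaces of the leaves, coming from Lefschetz charts. Let $\zeta$ be a closed form in the class $a$, equal to $\Omega_0$ near $q^{-1}(A)$.

Over a small ball $O_i\subset N$ there is a closed $2$-form $\Omega_i$ which is positive on the fibers and tames $J$ \cite{Go05}. Since the fibers are irreducible, we can scale it so that $\Omega_i=\zeta+\dif\theta_i$. Over the zeros of $\beta$ we take $\Omega_i$ to be the pullback of an area form on the fiber. We add to the cover a neighborhood $O_0$ of $A$, with $\theta_0=0$. Choose a partition of unity $\rho_i$, in which a single function is non-zero near $A$ and near each zero of $\beta$, and put
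\[\Omega:=\zeta+\dif\sum_i(\rho_i\circ q)\,\theta_i.\]
On the leafwise kernel of $\dif q$ this form equals $\sum_i\rho_i\Omega_i$. So $\Omega$ is positive on the fibers and tames $J$.

Let $\chi\ge0$ be a function on $N$ which vanishes near $A$ and equals $1$ outside a neighborhood of $A$ over which $\Omega=\Omega_0$. The leafwise form $\omega:=\Omega+Cq^*(\chi\omega_N)$ is closed, and
\[\omega^2=\Omega^2+2C\,\Omega\wedge q^*(\chi\omega_N).\]
The second term is non-negative. It is positive where $\chi=1$, except at the critical points. The first term is positive near the critical points and where $\Omega=\Omega_0$.

Near a zero of $\beta$, the inverse of $\omega$ is the product of the symplectic fiber with $(N,C^{-1}\pi_N)$. This extends smoothly, with an $\mathfrak{sl}_2$-leaf. Elsewhere $\omega^2>0$ for large $C$, by compactness.
\end{proof}

\subsection{Folds}

Let $X\to Z$ be a bundle of closed oriented surfaces over a closed oriented surface. Call a symplectic form on $X$ \emph{fibered} if it is positive on the fibers and induces the orientation of $X$.

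\begin{lemma}\label{lem:fold}
Assume that $X_+\to Z$ has closed fibers, that the neck is non-separating, and that there is a section disjoint from $\PP\times[-1,1]$. Then the fold along $\PP$ has a Poisson structure with exactly one singular leaf, which is an $\mathfrak{sl}_2$-leaf. Its boundary components $X_\pm$ are leaves, with fibered forms.
\end{lemma}

\begin{proof}
Let $\theta$ be a connection form on $\PP$, and let $z$ be the coordinate on $[-1,1]$. We choose the signs so that $\dif z\wedge\theta$ is positive on the fibers.

A large multiple of the Poincar\'e dual of the section has a representative $\zeta$ which equals $\dif(z\theta)$ on $\PP\times[-1,1]$. We repeat the patching argument above. The local forms $\Omega_i$ can be taken equal to $\zeta$ on $\PP\times[-1,1]$. The primitives $\theta_i$ can be taken to vanish there, because the complement of the neck in the fiber is connected. We obtain a closed form $\Omega$, positive on the fibers and equal to $\dif(z\theta)$ on $\PP\times[-1,1]$. For an area form $\omega_Z$ and large $C$, the form $\Omega+C\omega_Z$ is fibered.

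Outside $\mathcal N$ we use this form on all levels of $f$. On $\mathcal N$ we use the bivector field
\[\pm\pi_0+\mathrm{hor}\big((C\omega_Z+z\,\dif\theta)^{-1}\big),\]
where $\mathrm{hor}$ is the horizontal lift. It is smooth for large $C$. In cylindrical coordinates $(\vartheta,z,f)$ we have $\pi_0=\partial_\vartheta\wedge\partial_z$. So, for one choice of sign, and off the $z$-axis, this bivector field is inverse to the closed form $\dif(z\theta)+C\omega_Z$ on the levels of $f$. Hence it is Poisson, and it matches the structure outside $\mathcal N$.
\end{proof}

\subsection{Gluing}\label{sub:glue}

Any two fibered forms on $X\to Z$ are joined by a path of symplectic forms. Indeed, adding a non-negative multiple of $\omega_Z$ preserves fibered forms, and the segment between two of them becomes symplectic after adding a large multiple.

Hence two Poisson manifolds which have $X$ as a boundary leaf, both with fibered forms, can be glued along $X$. We insert $X\times[0,1]$ with a path of symplectic forms, and reparametrize the path to be constant near the seams. This creates no singular leaves.

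\section{Reduction to a block}\label{sec:red}

In this section we prove Theorem \ref{main}, assuming Proposition \ref{prop:embed}.

\subsection{Blocks}

Let $H$ be a handlebody in the interior of $D^3$, and let $Z\times[-\epsilon,\epsilon]$ be an outer collar of $H$. A \emph{block} is a map $q:U\to D^3$ of the following form:
\begin{itemize}
\item Over $H$, it is a surface bundle.
\item Over $Z\times[-\epsilon,\epsilon]$, it is a fold with non-separating neck, and $X_-$ lies over $\partial H$.
\item Over the rest, it is a Lefschetz fibration with non-separating vanishing cycles, whose critical values are arcs with ends on $\partial D^3$. Its fiber $P$ has one boundary component.
\item Near the boundary of the fibers it is trivialized, so $\partial U\supset\partial P\times D^3$.
\end{itemize}

Let $S\subset U$ be the singular surface of the fold. Off $S$ and the Lefschetz critical arcs we have
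\begin{equation}\label{eq:split}
TU\simeq\ker\dif q\oplus\R^3,
\end{equation}
and $\ker\dif q$ is an oriented plane bundle. The arcs have codimension four, so \eqref{eq:split} defines a $\spc$ structure $\s_U$ on $U\setminus S$. Its first Chern class takes the value $\pm2$ on the sphere linking $S$.

The following result will be proven in Section \ref{sec:top}.

\begin{proposition}\label{prop:embed}
Every closed connected oriented $5$-manifold $M$ contains a block $U$ such that $E:=M\setminus\mathrm{int}\,U$ is connected and $\s_U|_{\partial U}$ extends over $E$.
\end{proposition}

\subsection{The complement of the block}

Write $I=[0,1]$ and $D^3=D^2\times I$. We arrange that all critical arcs enter through the bottom and leave through the top. Then
\[\partial U=R_-\cup(\Gamma\times I)\cup R_+,\]
where $R_\pm\to D^2$ are Lefschetz fibrations with fiber $P$ and only positive critical points. They induce the same open book on $\Gamma=\partial R_\pm$.

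We make $R_\pm$ into exact symplectic Lefschetz fibrations which agree near the boundary. After rounding corners, they are Weinstein fillings of the same contact manifold $\Gamma$ \cite{AO,GP}.

Their symplectic forms define an almost contact structure along $\partial U$. Because the fibers are symplectic, its $\spc$ structure is $\s_U$. The homotopy groups of $SO(5)/U(2)=\mathbb{CP}^3$ vanish in degrees $3$ to $6$. So this almost contact structure extends over $E$ as soon as its $\spc$ structure does.

We now use the following combination of two known results.

\begin{theorem}[\cite{BEM}; \cite{HH}, see also \cite{BHH}]\label{thm:contact}
Let $R_\pm$ be Weinstein domains with the same contact boundary $\Gamma$. Let $E$ be a compact connected manifold with boundary $R_-\cup(\Gamma\times I)\cup R_+$, over which the almost contact structure above extends. Then there are
\begin{itemize}
\item a Weinstein cobordism $C$ from $\Gamma$ to a contact manifold $K$, and
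\item a symplectomorphism $\varphi$ between the completions of $R_+\cup C$ and $R_-\cup C$, equal to the identity at infinity,
\end{itemize}
such that for every $U$ with the same boundary as $E$,
\begin{equation}\label{eq:ob}
U\cup E\simeq\big(U\cup(C\times I)\big)_\varphi\cup(K\times D^2).
\end{equation}
The subscript means that the top $R_+\cup C$ is glued to the bottom $R_-\cup C$ by $\varphi$.
\end{theorem}

Indeed, the relative h-principle of \cite{BEM} gives a contact structure on $E$ whose boundary is convex, with regions $R_\pm$. By \cite{HH}, such a contact manifold has a partial open book decomposition. This means that $E$ is a collar of its boundary, together with contact handles $C\times I$ and a contact handlebody $W\times I$. The boundary of the handlebody identifies both $R_+\cup C$ and $R_-\cup C$ with the page $W$, and this gives $\varphi$.

\subsection{Proof of Theorem \ref{main}}

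We may assume that $M$ is connected. Choose $U$ as in Proposition \ref{prop:embed}, and apply Theorem \ref{thm:contact}.

\medskip
\noindent\underline{Extending the fibration}. The $1$-handles of $C$ can be attached along the boundary of the fiber. After positive stabilizations of the open book, the $2$-handles can be attached along homologically non-trivial curves in the pages \cite{AO,Pla}. So, after a Weinstein homotopy of $C$, the manifolds
\[W_\pm:=R_\pm\cup C\]
are exact Lefschetz fibrations over $D^2$ with a common fiber $P'\supset P$. They agree near the boundary, and they are products near $\partial P'\times D^2$. The homotopy takes place in the common part $C$, so we still have a symplectomorphism $\varphi$ as above. After conjugating it by the Liouville flows, it is a symplectomorphism $W_+\to W_-$ which is the identity near the boundary.

The map $q$ extends to $U\cup(C\times I)$, with fiber $P'$ and some additional vertical critical arcs. Moreover
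\[K=P'_\psi\cup(\partial P'\times D^2),\]
where $P'_\psi\to S^1$ is the mapping torus of the total monodromy. We insert a product region $W_+\times I$ where $\varphi$ is applied. Then \eqref{eq:ob} says that
\[M\setminus(\partial P'\times D^4)\quad\text{fibers over}\quad S^3=(D^2\times S^1)\cup(S^1\times D^2),\]
with Lefschetz singularities and one fold, except over a box $\mathcal B=D^2\times I$. Over $\mathcal B$ lies the product region, whose two ends are fibered in different ways. Each critical arc runs from the top of $\mathcal B$ to its bottom.

\medskip
\noindent\underline{Closing the fibers}. Let $B$ be a small ball of regular values in the second solid torus, and let $B'$ be its complementary ball in $S^3$. Put
\[V:=P'\times I,\qquad F:=\partial V=P'\cup\overline{P'}.\]
The piece $(P'\times B)\cup(\partial P'\times D^4)$ of $M$ is $P'\times B$ with a collar added along $\partial P'\times B$. It is therefore a copy of $P'\times D^3$, whose boundary part $\partial P'\times D^3$ is $\partial P'\times B'$. Splitting off a collar of $\partial D^3$, we write it as
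\[(\overline{P'}\times B')\cup(V\times S^2).\]
Hence
\begin{equation}\label{eq:dec}
M=X\cup_{F\times S^2}(V\times S^2),
\end{equation}
where $X$ is obtained from the part of $M\setminus(\partial P'\times D^4)$ over $B'$ by attaching $\overline{P'}\times B'$.

The fibers of $X$ are closed. All vanishing cycles are non-separating in $F$, because $F$ retracts onto $P'$. A point of $\overline{P'}$ defines a section. Let $a$ be its Poincar\'e dual class.

\medskip
\noindent\underline{The Poisson structure}. Extend the area form of $P'$ to $F$. This extends the symplectic forms of $W_\pm$ to $W_\pm\cup(\overline{P'}\times D^2)$, and $\varphi$ extends by the identity. So over $\mathcal B$ we have a product Poisson structure, with leaves the levels of the coordinate $t\in I$.

Near $\partial\mathcal B$, its leafwise form comes from a closed form $\Omega_0$. The Liouville forms of $W_\pm$ agree near the boundary. Therefore $\Omega_0$ is the sum of an exact form and of a form pulled back from the interior of $\overline{P'}$. Its class is a positive multiple of $a$.

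Let $N\subset B'$ be the region outside $H$ and its collar. Let $N_0\subset N$ be the union of $\mathcal B$ with thin tubes around the critical arcs. The form $\dif t$ extends to $N_0$ as a nowhere vanishing closed form which is positive along the arcs. By Lemma \ref{lem:base} it extends to a saddle form on $N$. This orients $Z$ and $\partial B'$. We now put Poisson structures on the four pieces of \eqref{eq:dec}:
\begin{itemize}
\item Over $N$, apply Lemma \ref{lem:lef} to $N\setminus\mathrm{int}\,\mathcal B$, with $A=\partial\mathcal B$. The result matches the structure over $\mathcal B$.
\item Over the collar of $H$, apply Lemma \ref{lem:fold}.
\item Over $H$, apply Lemma \ref{lem:lef} to a saddle form inducing the given orientation of $Z$.
\item On $V\times S^2$, take the product of the structure given by a saddle form on $V$ with an area form on $S^2$. Choose the signs so that $F$ and $S^2=\partial B'$ get their given orientations.
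\end{itemize}
In each piece, the boundary consists of leaves with fibered forms, and all singular leaves are closed $\mathfrak{sl}_2$-leaves. We glue the pieces as in Subsection \ref{sub:glue}. \qed

\section{The topology}\label{sec:top}

It remains to prove Proposition \ref{prop:embed}. We first build a block which depends only on a surface and on a class modulo two.

\begin{proposition}\label{prop:block}
Let $\Sigma$ be a closed connected oriented surface of genus $g\ge1$, and let $w\in H^2(\Sigma;\Z_2)$. There are a block $U$ and a map $u_0:U\to\Sigma$ such that:
\begin{itemize}
\item[(a)] $u_0$ is an isomorphism on $\pi_1$, and $u_0|_S$ has degree $\pm1$;
\item[(b)] $w_2(U)=u_0^*w$;
\item[(c)] the pair $(U,\partial U)$ is $2$-connected.
\end{itemize}
\end{proposition}

Property (a) will let $S$ represent the dual of $W_3(M)$. Properties (b) and (c) will let us embed $U$ in $M$. We prove the proposition in Subsections \ref{sub:mark}--\ref{sub:U}. For point-pushing maps and the Birman exact sequence we refer to \cite{FM}.

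\subsection{Admissible curves}\label{sub:mark}

Let $\Pi:=\pi_1(\Sigma)$, and let $\widetilde\Pi$ be the central extension of $\Pi$ by $\{\pm1\}$ with class $w$. Let $Q$ be a connected oriented surface with a base point on its boundary, and let $SQ$ be its unit tangent bundle. A \emph{marking} of $Q$ is a homomorphism
\[\kappa:\pi_1(SQ)\to\widetilde\Pi\]
which sends the fiber to $-1$. It induces a homomorphism $\rho:\pi_1(Q)\to\Pi$. A marking with trivial $\rho$ is a spin structure.

If $\gamma$ is a simple closed curve with $\rho(\gamma)=1$, its tangent lift gives a sign $\kappa(\gamma)=\pm1$. For a band sum of two such curves,
\begin{equation}\label{eq:band}
\kappa(\gamma\#\gamma')=-\kappa(\gamma)\kappa(\gamma').
\end{equation}
We call $\gamma$ \emph{admissible} if it is non-separating, $\rho(\gamma)=1$ and $\kappa(\gamma)=1$. The Dehn twist $\tau_\gamma$ then preserves $\kappa$. We call $\tau_\gamma^{\pm1}$ an \emph{admissible twist}.

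\begin{lemma}\label{lem:spin}
If $Q$ has genus at least five and one boundary component, and $\rho$ is trivial, then every mapping class which preserves $\kappa$ is a product of admissible twists.
\end{lemma}

\begin{proof}
Choose a framing $\xi$ of $Q$ whose winding numbers reduce to $\kappa$ modulo two. By Calderon and Salter \cite{CS}, the stabilizer of $\xi$ is generated by twists along non-separating curves of winding number zero. These curves are admissible.

A mapping class which preserves $\kappa$ changes $\xi$ by an element of $2H^1(Q,\partial Q)\simeq2H_1(Q)$. Let $\gamma$ be admissible, and let $\gamma'$ bound a genus one subsurface together with $\gamma$. Their winding numbers differ by $2$. So $\gamma'$ is admissible, and $\tau_\gamma\tau_{\gamma'}^{-1}$ acts trivially on homology and changes $\xi$ by $\pm2[\gamma]$. By \eqref{eq:band}, the admissible curves generate $H_1(Q)$. Hence the given mapping class preserves $\xi$ after multiplication by admissible twists.
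\end{proof}

\subsection{The fiber}

From now on, $Q$ is the boundary connected sum of $\Sigma^\circ$ and $Q_0$. Here $\Sigma^\circ$ is $\Sigma$ minus a disc, with standard generators $a_i,b_i$. The surface $Q_0$ has genus two and one boundary component, with standard curves $d_1,e_1,d_2,e_2$. Choose a marking of $Q$ such that $\rho$ is the obvious map on $\Sigma^\circ$, and such that the four curves in $Q_0$ are admissible.

Fix two points $p,r\in Q_0$ away from the two handles. Let $Q^\circ$ be the complement of small discs around them, and define
\[P:=\partial(Q^\circ\times I)\setminus(\text{a disc in }(\partial Q\cap\Sigma^\circ)\times I).\]
Thus $P$ consists of two sheets, joined along $\partial Q$ and by two tubes. The tube at $p$ will be the neck. Surgery on it gives the surface $P_-$, defined in the same way but with only the disc around $r$ removed.

The marking of $Q$ extends to the frame bundle of $Q\times I$, and so it induces a marking of $P$. A mapping class $y$ of $(Q,\{p,r\})$ has a \emph{double} $\widehat y$, the restriction of $y\times\mathrm{id}$ to $P$. Twists about the boundaries of the two discs have trivial doubles, so $y\mapsto\widehat y$ is a well-defined homomorphism. If $y$ preserves $\kappa$, so does $\widehat y$.

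\begin{lemma}\label{lem:kernel}
On $Q\setminus\{r\}$ and on $P$, the kernel of $\rho$ is normally generated by finitely many admissible curves.
\end{lemma}

\begin{proof}
In both cases the kernel is normally generated by $d_1,e_1,d_2,e_2$ and by finitely many simple closed curves $x$ disjoint from these. For $Q\setminus\{r\}$, take $\partial\Sigma^\circ$ and a circle around $r$. For $P$, take in addition $\partial P$, the neck, the copies of the four curves on the other sheet, and meridians for the remaining handles of $Q^\circ\times I$.

By \eqref{eq:band}, one of $x\#d_1$ and $x\#d_1\#d_2$ has $\kappa=1$. Both meet $e_1$ once, so they are non-separating. We can replace $x$ by the admissible one.
\end{proof}

\subsection{The monodromy}

Let $\mathcal G$ be the group of mapping classes of $Q$ which fix $p$ and $r$ and preserve $\kappa$. It contains the maps $\Push(x)$ which push $p$ along a loop $x$ in $Q\setminus\{r\}$.

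Each $y\in\mathcal G$ has a \emph{trace} in $\Pi$. It is obtained by applying $\rho$ to the loop formed by an arc from $\partial Q$ to $p$ and by its image under $y$. We use conventions in which $\Push$ and the trace are homomorphisms, and $\Push(x)$ has trace $\rho(x)$. Admissible twists, and maps which push only $r$, have trivial trace.

\begin{lemma}\label{lem:mon}
There are $h>g$ and $A_k,B_k\in\mathcal G$, for $1\le k\le h$, such that
\[[A_1,B_1]\cdots[A_h,B_h]=1\]
and:
\begin{itemize}
\item[(i)] each $B_k$ has the form $\Push(x_k)$;
\item[(ii)] each $\widehat A_k$ is a product of admissible twists of $P$;
\item[(iii)] for $k\le g$, the traces of $A_k$ and $B_k$ are $a_k$ and $b_k$; for $k>g$, the trace of $A_k$ is trivial;
\item[(iv)] $x_h$ is a simple loop isotopic to $e_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma$ be the half twist exchanging $p$ and $r$ along an arc in $Q_0$. Its double is supported in the part of $P$ over $Q_0$. This is a surface of genus six with one boundary component, on which $\rho$ is trivial. By Lemma \ref{lem:spin}, $\widehat\sigma$ is a product of admissible twists. For $k\le g$ put
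\[A_k:=[\Push(a_k),\sigma],\qquad B_k:=\Push(b_k).\]
The element $A_k$ is a conjugate of $\sigma$ times $\sigma^{-1}$, and this gives (ii). It is also $\Push(a_k)$ times a map which pushes only $r$, and this gives (iii).

Let $m:=[A_1,B_1]\cdots[A_g,B_g]$. If we forget $p$, then all $B_k$ become trivial, and so does $m$. By the Birman exact sequence, $m=\Push(\mu)$ for some $\mu\in\pi_1(Q\setminus\{r\},p)$. Taking traces gives $\rho(\mu)=\prod_k[a_k,b_k]=1$. By Lemma \ref{lem:kernel}, $\mu^{-1}$ is a product of conjugates of admissible curves and their inverses.

Let $\gamma$ be an admissible curve, and let $x$ be a loop at $p$ which crosses it once. Then
\[[\tau_\gamma^{\pm1},\Push(x)]=\Push\big(\tau_\gamma^{\pm1}(x)\,x^{-1}\big),\]
and the loops on the right are conjugate to $\gamma$ and $\gamma^{-1}$. Conjugation by a push of $p$ preserves the form of these commutators. So $m^{-1}$ is a product of commutators $[A_k,B_k]$, in which $A_k=\tau_\gamma^{\pm1}$ is an admissible twist and $B_k$ is a push of $p$. The double of $\tau_\gamma$ is a product of two admissible twists, one on each sheet. Finally, we append the pair $A_h=1$, $B_h=\Push(e_1)$.
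\end{proof}

\subsection{The block (proof of Proposition \ref{prop:block})}\label{sub:U}

Let $H\subset D^3$ be an unknotted handlebody of genus $h$. Let $l_k,m_k$ be standard generators of $\pi_1(Z)$, where $m_k$ bounds a disc in $H$, and $l_k$ bounds a disc $D_k$ outside.

The assignment $l_k\mapsto A_k$, $m_k\mapsto B_k$ defines a $Q$-bundle over $Z$ with two disjoint sections $p$ and $r$. Doubling gives a $P$-bundle $X_+$, and the necks form a circle bundle $\PP$. We take the fold along $\PP$.

The monodromy of $X_-$ is obtained by forgetting $p$. By (i) it is trivial on the $m_k$, so $X_-$ extends over $H$.

By (ii), the restriction of $X_+$ to $l_k$ bounds a Lefschetz fibration $T_k\to D_k$, with critical points of both signs and admissible vanishing cycles. We insert into each factorization the pairs $\tau_\gamma\tau_\gamma^{-1}$, for all the curves $\gamma\subset P$ of Lemma \ref{lem:kernel}. Then
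\begin{equation}\label{eq:Tk}
\pi_1(T_k)=\Pi.
\end{equation}
The ball $D^3$ is the union of $H$, its collar, the thickened discs $D_k\times I$, and a collar of $\partial D^3$. Attaching $T_k\times I$ over $D_k\times I$, we obtain a block $U$.

\medskip
\noindent\underline{Properties (a) and (b)}. Every loop in the base becomes contractible in $\partial P\times D^3$. So, by van Kampen's theorem, the fundamental group of the frame bundle of $U$ is obtained from that of its restriction to $P$ by three kinds of relations:
\begin{itemize}
\item the tangent lifts of the vanishing cycles are trivial;
\item $\widehat y(x)=x$, for $y=A_k,B_k$;
\item the tangent lift of the neck equals the class of the fiber.
\end{itemize}
The marking respects all of them. For the last one, note that the neck bounds a disc in $Q\times I$. Hence $\kappa$ extends to the frame bundle of $U$.

By \eqref{eq:Tk}, we obtain $\pi_1(\partial U)=\pi_1(U)=\Pi$. This isomorphism is induced by a map $u_0:U\to\Sigma$. The fundamental group of the frame bundle is then the extension $\widetilde\Pi$, which means that $w_2(U)=u_0^*w$.

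The homomorphism $\pi_1(S)\to\Pi$ is given by the traces. By (iii), the first $g$ handles of $S$ map to $\Sigma$ with degree $\pm1$. Each of the others maps through a circle. So $u_0|_S$ has degree $\pm1$.

\medskip
\noindent\underline{Property (c)}. By the Hurewicz theorem, it suffices to show that
\[H_2(U,\partial U;\Lambda)=0,\qquad\text{where }\Lambda:=\Z[\Pi].\]
We build $U$ inwards from a collar of $\partial U$, in three stages.

First we attach $T_k\times I$ along $(T_k\times\partial I)\cup(\partial P\times D_k\times I)$. In degree two this contributes $H_1(T_k,\partial P;\Lambda)$. This module is generated by arcs $\alpha\subset P$ with ends at the base point on $\partial P$. Denote the resulting classes by $[\alpha]_k$. By \eqref{eq:Tk}, the class $[\alpha]_k$ depends only on $\rho(\alpha)$, and it vanishes if $\rho(\alpha)=1$.

Next we attach the fold. Up to homotopy, this glues in the disc bundle over $Z$ with boundary $\PP$. In degree two it contributes one generator $\nu$, a disc bounded by the neck.

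Finally we attach the bundle over $H$. The pair $(P_-,\partial P)$ has cells of dimension at least one, and $(H,\partial H)$ has cells of dimension at least two. So all new cells have dimension at least three.

Thus $H_2(U,\partial U;\Lambda)$ is generated by $\nu$ and the classes $[\alpha]_k$. We may take $\alpha$ to run in the top sheet, away from its ends. Over the disc in $H$ bounded by $m_k$, the $P_-$-bundle is trivial. The product of $\alpha$ with this disc is a $3$-chain, whose boundary is $\alpha\times m_k$ modulo $\partial U$.

In this trivialization, the point $p$ moves along the loop $x_k$ as we go around $m_k$. Each time it crosses $\alpha$, the cycle $\alpha\times m_k$ picks up a disc bounded by the neck. The rest of the cycle lies in $X_+$. It passes once over $D_k\times I$ and misses the other thickened discs. Therefore
\[[\alpha]_k=\sum_j\pm g_j\,\nu,\qquad g_j\in\Pi,\]
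with one term for each intersection point of $\alpha$ and $x_k$.

Take $k=h$, and let $\alpha$ be an arc parallel to $d_1$. By (iv) there is exactly one intersection point. Since $\rho(\alpha)=1$, we obtain $\nu=0$. The same relation now shows that all classes $[\alpha]_k$ vanish. \qed

\subsection{The embedding (proof of Proposition \ref{prop:embed})}

The argument is a relative form of surgery below the middle dimension, in the spirit of \cite{Kreck}.

Choose a map $j:\Sigma\to M$ from a connected surface of genus at least one which represents the dual of $W_3(M)$. Apply Proposition \ref{prop:block} with $w=j^*w_2(M)$, and put $u:=j\circ u_0$.

By (c) and duality, the cohomology of $U$ vanishes above degree two, for all local coefficients. So (b) gives a stable isomorphism $TU\simeq u^*TM$. After a homotopy, $u$ embeds $S$ in $M$. After a further homotopy, it identifies a closed tubular neighborhood $\mathcal T$ of $S$ in $U$ with one in $M$, and the stable isomorphism equals $\dif u$ on $\mathcal T$. By (a), $S$ is dual to $W_3(M)$.

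\medskip
\noindent\underline{The $\spc$ structures match on $\mathcal T\setminus S$}. The class $W_3$ vanishes on $M\setminus S$, so there is a $\spc$ structure $\s$ on it. Let $2k$ be the value of $c_1(\s)$ on the linking sphere. By \eqref{eq:W3}, $(k-1)[S]=0$. Using the exact sequence
\[H^2(M\setminus S)\to H^3(M,M\setminus S)=\Z\to H^3(M),\]
we can modify $\s$ so that $k=1$. After conjugating $\s$ if necessary, $c_1(\s)$ and $c_1(\s_U)$ agree on the linking sphere.

On the sphere bundle $\partial\mathcal T$, these classes then differ by $n$ times the pullback of the generator of $H^2(S)$. So their squares differ by $\pm4n$. The square of $c_1(\s)$ vanishes, because $\partial\mathcal T$ bounds in $M\setminus S$. By \eqref{eq:split}, the square of $c_1(\s_U)$ is $p_1(TU)$, which vanishes because $\partial\mathcal T$ bounds $\mathcal T$. Hence $n=0$. Since $H^2(\partial\mathcal T)$ is torsion free, $\s$ and $\s_U$ are isomorphic on $\mathcal T\setminus S$.

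\medskip
\noindent\underline{A cobordism}. Glue $\mathcal T\times\{1\}\subset M\times I$ to $\mathcal T\times\{0\}\subset U\times I$. The result is a $6$-dimensional cobordism $Y$ from $M$ to a closed manifold
\[M_1=U\cup E_1,\]
where $U=U\times\{1\}$ and $E_1$ is connected. It contains a cylinder $\mathcal S\simeq S\times I$ joining the two copies of $S$. The structures $\s$ and $\s_U$ define a $\spc$ structure on $Y\setminus\mathcal S$. The map $u$ defines a retraction $Y\to M$, covered by a stable isomorphism of tangent bundles.

By surgeries on circles and $2$-spheres in the interior of $Y$, we make this retraction $3$-connected \cite[Chapter 1]{WallS}. These spheres can be chosen disjoint from $\mathcal S$. Surgery on a circle is compatible with the $\spc$ structure. Each $2$-sphere has trivial normal bundle, so $c_1$ is even on it. Adding spheres which link $\mathcal S$ makes this value zero, and does not change the homotopy class in $Y$. So we keep a $\spc$ structure on $Y\setminus\mathcal S$, which restricts to $\s_U$ on $U\setminus S$. Now $(Y,M)$ is $2$-connected.

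Remove a thin open tube around $\mathcal S$, and denote the complements by $Y^\circ$, $M^\circ$, $M_1^\circ$ and $U^\circ$. The tube has codimension three and is a product. So the fundamental groups and the relative homology groups do not change, and $(Y^\circ,M^\circ)$ is $2$-connected. By \cite{WallG}, $Y^\circ$ is built on $M^\circ$ with handles of index at least three. Equivalently, it is built on $M_1^\circ=U^\circ\cup E_1$ with handles of index at most three. Since $Y^\circ$ is connected, no $0$-handles are needed.

\medskip
\noindent\underline{Moving the handles off the block}. The pair $(U^\circ,\partial U)$ is also $2$-connected. To see this, consider the exact sequence with coefficients in $\Lambda$:
\[H_3(U,\partial U)\to H_3(U,U^\circ)\to H_2(U^\circ,\partial U)\to H_2(U,\partial U)=0.\]
By duality, the first map is the restriction $H^2(U;\Lambda)\to H^2(S;\Lambda)$. It is onto, because $H^2(\Sigma;\Lambda)\to H^2(S;\Lambda)$ is an isomorphism by (a).

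We attach the handles one at a time. Suppose that the current level is $U^\circ\cup E'$, with $E'$ connected. Then the pair $(U^\circ\cup E',E')$ is $2$-connected. So the next attaching sphere is homotopic to an embedded sphere in $E'$. For spheres of dimension at most one, this implies that they are isotopic.

For a $2$-sphere, a generic homotopy is an isotopy except at finitely many crossing changes. Each crossing change is a finger move along an arc with ends on the sphere. In dimension five, its effect up to isotopy depends only on a sign and on the homotopy class of the arc. If the sphere lies in $E'$, then the arc can be moved into $E'$, and the finger move can be performed there. Starting from the sphere in $E'$ and following the homotopy, we see that the attaching sphere is isotopic into $E'$.

Thus all handles can be attached away from $U^\circ$, and $Y^\circ$ contains a product $U^\circ\times I$ joining its two ends. We conclude that $M^\circ=U^\circ\cup E$ with $E$ connected, and so $M=U\cup E$. The $\spc$ structure of $Y^\circ$ restricts to one on $E$ which extends $\s_U|_{\partial U}$. \qed

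\begin{thebibliography}{KKMM}
\small
\bibitem[AO]{AO} S.~Akbulut, B.~Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).
\bibitem[ADK]{ADK} D.~Auroux, S.~Donaldson, L.~Katzarkov, \emph{Singular Lefschetz pencils}, Geom. Topol. 9 (2005).
\bibitem[BEM]{BEM} M.~S.~Borman, Y.~Eliashberg, E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).
\bibitem[BHH]{BHH} J.~Breen, K.~Honda, Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.
\bibitem[CS]{CS} A.~Calderon, N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of abelian differentials}, J. Eur. Math. Soc. 25 (2023).
\bibitem[CK]{CK} G.~Cavalcanti, R.~Klaasse, \emph{Fibrations and log-symplectic structures}, J. Symplectic Geom. 17 (2019).
\bibitem[Ch]{Chen} J.~G.~Chen, \emph{Closed hyperbolic manifolds without $\spc$ structures}, preprint (2025).
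\bibitem[Co]{Conn} J.~Conn, \emph{Normal forms for smooth Poisson structures}, Ann. of Math. 121 (1985).
\bibitem[EF]{EF} J.~Etnyre, T.~Fuller, \emph{Realizing $4$-manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006).
\bibitem[ESTV]{ESTV} M.~Evangelista-Alvarado, P.~Su\'arez-Serrato, J.~Torres Orozco, R.~Vera, \emph{On Bott--Morse foliations and their Poisson structures in dimension 3}, arXiv:1801.09735.
\bibitem[FM]{FM} B.~Farb, D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[FF]{FF} R.~L.~Fernandes, P.~Frejlich, \emph{An h-principle for symplectic foliations}, arXiv:1010.3447.
\bibitem[GT]{GT} F.~Gironella, L.~Toussaint, \emph{Existence of conformal symplectic foliations on closed manifolds}, arXiv:2111.00550.
\bibitem[GP]{GP} E.~Giroux, J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).
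\bibitem[Go1]{Go95} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem[Go2]{Go05} R.~Gompf, \emph{Locally holomorphic maps yield symplectic structures}, Comm. Anal. Geom. 13 (2005).
\bibitem[HH]{HH} K.~Honda, Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.
\bibitem[KKMM]{KKMM} N.~Kasuya, H.~Kodama, Y.~Mitsumatsu, A.~Mori, \emph{Lefschetz fibrations on the Milnor fibers of cusp and simple elliptic singularities}, arXiv:2111.00749.
\bibitem[Kr]{Kreck} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[MZ]{MZ} I.~M\u{a}rcu\cb{t}, F.~Zeiser, \emph{The Poisson cohomology of $\sls$}, arXiv:1911.11732.
\bibitem[Mi]{Mit} Y.~Mitsumatsu, \emph{Leafwise symplectic structures on Lawson's foliation}, arXiv:1101.2319.
\bibitem[Mo]{Mori} A.~Mori, \emph{A note on Mitsumatsu's construction of a leafwise symplectic foliation}, arXiv:1202.0891.
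\bibitem[Pl]{Pla} O.~Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004).
\bibitem[Wa1]{WallS} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.
\bibitem[Wa2]{WallG} C.~T.~C.~Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).
\bibitem[We]{Wein} A.~Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983).
\end{thebibliography}
\end{document}
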